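\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Almost positive curvature on $SU(3)$ and quasi-positive curvature on a rank $3$ symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct non-negatively curved metrics on $SU(3)$ whose sectional curvatures are all positive outside a closed set of codimension two. We also construct an almost positively curved metric on $\C P^2\times\C P^2$ and a quasi-positively curved metric on the rank $3$ symmetric space $SU(3)\times \C P^2$. All three are quotients of a new family of non-negatively curved left invariant metrics, which come from the Hardy space of the disc and are not Cheeger deformations.
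\end{abstract}

\section{Introduction}

Few closed manifolds are known to carry positive sectional curvature, and two intermediate conditions are used to probe the gap between positive and non-negative curvature. A non-negatively curved metric is \emph{quasi-positively curved} if there is a point at which every $2$-plane has positive curvature, and \emph{almost positively curved} if such points are dense. Examples may be found in \cite{Wi,Ke,KT,DW,GL}.

Compact symmetric spaces of higher rank are the basic test case. The generalized Hopf conjecture \cite{Zi} predicted that none of them has a positively curved metric. Wilking \cite{Wi} found almost positive curvature on $S^2\times S^3$ and $S^6\times S^7$. Recently Brendle and Hung \cite{BH} disproved the conjecture on $S^2\times S^2$, and Guo, Fang and Lu \cite{GFL1,GFL2} treated $S^2\times S^3$ and $S^3\times S^3$. Much less is known about irreducible spaces. The only simply connected quasi-positively curved example we know of in the literature is the Grassmannian $Gr_2(\R^7)$. Its metric is due to Kerr and Tapp \cite{KT}, and DeVito and Nance \cite{DN} proved that it is almost positively curved. We know of no earlier quasi-positively curved metric on a simple Lie group of rank at least $2$, or on any symmetric space of rank at least $3$. We give examples of both kinds.

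\begin{theorem}\label{main}
The group $SU(3)$ admits almost positively curved metrics arbitrarily $C^\infty$-close to a bi-invariant metric. They are invariant under conjugation by $SO(3)$ and descend to $PSU(3)$.
\end{theorem}

By Synge's theorem, $PSU(3)$ has no positively curved metric. Whether $SU(3)$ has one is not settled here.

The points with a zero-curvature plane can be listed exactly. The answer involves a constant $\tau<0$ determined by the metric.

\begin{theorem}\label{main2}
There is a zero-curvature plane at $g\in SU(3)$ iff some unit vector $v\in\R^3$ satisfies one of the following conditions.

1. $gv\in\C v$.

2. $gv\perp v$, and $Q_-$ is a real multiple of $\re Q_++i\tau\im Q_+$, where $Q_\pm=(g^{\pm1}v)(g^{\pm1}v)^*-\frac12(I-vv^*)$.

These points form a compact set of dimension $6$.
\end{theorem}

\begin{theorem}\label{main3}
The manifold $\C P^2\times\C P^2$ admits an almost positively curved metric, and $SU(3)\times\C P^2$ admits a quasi-positively curved metric.
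\end{theorem}

As in \cite{DN}, we use Wilking's doubling trick \cite{Wi}, writing $SU(3)$ as a quotient of $SU(3)\times SU(3)$. The usual choice of metric upstairs is a Cheeger deformation \cite{Ch}, but here that leaves a zero-curvature plane at every point (Proposition \ref{nocheeger}). The main step is to find a replacement.

Let $G$ be a compact Lie group with a bi-invariant metric $\langle\cdot,\cdot\rangle$. Let $\theta$ be an isometric involutive automorphism of $\g$, with $+1$ eigenspace $\kk$ and $-1$ eigenspace $\p$. Fix non-zero numbers $r_1,\dots,r_\ell\in(-1,1)$ with distinct absolute values, and put $z_j=\frac12(r_j+r_j^{-1})$. For $X=(X_1,\dots,X_\ell)\in\g^\ell$, define
\begin{equation}\label{cdef}
(cX)_i=\sum_{j}\frac{(X_j)_\kk+r_ir_j(X_j)_\p}{1-r_i^2r_j^2},\qquad
L_X(\lambda)=\sum_j\left(\frac{X_j}{\lambda-z_j}+\frac{\theta X_j}{\lambda+z_j}\right).
\end{equation}

\begin{theorem}\label{main4}
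Let $0<s<1/(12\|c\|)$ and $\Psi=1+sc$. The left invariant metric $\langle\Psi^{-1}\cdot,\cdot\rangle$ on $G^\ell$ is non-negatively curved. A plane $\operatorname{span}\{\Psi X,\Psi Y\}$ has zero curvature iff $[L_X(\lambda),L_Y(\lambda)]=0$ for all $\lambda$.
\end{theorem}

Paths of metrics of the form $(1+sc)^{-1}$ were studied by Huizenga and Tapp \cite{HT}. On commuting pairs, the cubic expression $T$ below is, up to a constant, their third derivative of curvature. Our metrics are not among their examples, even on $SO(4)$; see Proposition \ref{new}. The function $L_X$ is a Lax matrix of the type occurring in Gaudin's integrable spin system \cite{Ga}. The one fact we need about the Hardy space is that it is closed under brackets. This is the modified Yang--Baxter equation \cite{STS} for the Hilbert transform.

Section \ref{hardy} proves an inequality in the Hardy space, from which Section \ref{metric} derives Theorem \ref{main4}. Section \ref{apc} analyzes commuting $3\times3$ matrix polynomials and proves the statements on almost positive curvature. The rank $3$ example is treated in Section \ref{rank3}.

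\section{Loop Algebras and the Hardy Space}\label{hardy}

In a Lie algebra with an invariant inner product, the Jacobi identity gives
\begin{equation}\label{jacobi}
\langle[a,b],[a',b']\rangle=\langle[a,a'],[b,b']\rangle-\langle[a,b'],[b,a']\rangle .
\end{equation}
For any self-adjoint map $c$ and any vectors $X,Y$, put $U=[cX,Y]$, $V=[X,cY]$, and
\begin{align*}
N_c&=[cX,cY]-c(U+V),\\
T_c&=-\langle cU,V\rangle-\langle c[cX,X],[cY,Y]\rangle-\langle U+V,N_c\rangle.
\end{align*}

\begin{proposition}\label{key}
The map $c$ in \eqref{cdef} is positive semi-definite, and $|N_c|^2\le2\|c\|\,T_c$ for all $X,Y\in\g^\ell$. Moreover, $T_c=0$ iff $[L_X,L_Y]\equiv0$, and in this case $[X,Y]=0$.
\end{proposition}

\begin{proof}
Consider the real Lie algebra of Laurent series $f=\sum f_n\zeta^n$ which converge near the unit circle, with $f_n\in\kk$ for even $n$ and $f_n\in\p$ for odd $n$. Put $(f,h)=\sum\langle f_n,h_n\rangle$ and $f^*(\zeta)=f(1/\zeta)$. The adjoint of $[f,\cdot]$ is $-[f^*,\cdot]$. Let $\mathcal A$ be the subalgebra of series with no negative powers, and let $P$ be the orthogonal projection onto it. Then
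\begin{equation}\label{half}
(Pf,Ph)+(Pf^*,Ph^*)=(f,h)+\langle f_0,h_0\rangle.
\end{equation}

The map $\ev:\mathcal A\to\g^\ell$, $f\mapsto(f(r_1),\dots,f(r_\ell))$, is a homomorphism. Its adjoint is
$$\ev^*X=\frac12\sum_j\left(\frac{X_j}{1-r_j\zeta}+\frac{\theta X_j}{1+r_j\zeta}\right),$$
and $c=\ev\circ\ev^*$. Hence $c\ge0$ and $|\ev f|^2\le\|c\|\,\|f\|^2$.

Let $\xi=\ev^*X$, $\eta=\ev^*Y$ and $W=[\xi^*,\eta]$. For $f\in\mathcal A$,
$$\langle U,\ev f\rangle=-\langle Y,\ev[\xi,f]\rangle=-(\eta,[\xi,f])=(W,f).$$
So $\ev^*U=PW$. In the same way, $\ev^*V=PW^*$ and $\ev^*[cX,X]=P[\xi^*,\xi]$. Setting $\nu=[\xi,\eta]-P(W+W^*)$, we obtain $N_c=\ev\nu$ and
$$T_c=-(PW,PW^*)-(P[\xi^*,\xi],P[\eta^*,\eta])+\|P(W+W^*)\|^2-(W+W^*,[\xi,\eta]).$$

On the unit circle, write $\xi=\xi'+i\xi''$ and $\eta=\eta'+i\eta''$ with $\g$-valued real and imaginary parts. There $(\cdot,\cdot)$ is the $L^2$ product for normalized arc length, $*$ is complex conjugation, and the subscript $0$ denotes the mean. Put
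$$\alpha=[\xi',\eta'],\quad\beta=[\xi'',\eta''],\quad\gamma=[\xi',\eta''],\quad\delta=[\xi'',\eta'],\quad\mu=[\xi_0,\eta_0].$$
Then $W=\alpha+\beta+i(\gamma-\delta)$, $[\xi,\eta]=\alpha-\beta+i(\gamma+\delta)$ and $[\xi^*,\xi]=2i[\xi',\xi'']$. From \eqref{half} and \eqref{jacobi},
\begin{align*}
(PW,PW^*)&=\tfrac12\left(\|\alpha+\beta\|^2-\|\gamma-\delta\|^2+|W_0|^2\right),\\
(P[\xi^*,\xi],P[\eta^*,\eta])&=2(\alpha,\beta)-2(\gamma,\delta),\\
\|P(W+W^*)\|^2&=2\|\alpha+\beta\|^2+2|W_0|^2,\\
(W+W^*,[\xi,\eta])&=2\|\alpha\|^2-2\|\beta\|^2.
\end{align*}
Since $[\xi,\eta]$ lies in $\mathcal A$ and has constant term $\mu$, we have $\|\gamma+\delta\|^2=\|\alpha-\beta\|^2-|\mu|^2$ and $W_0=\mu+2\beta_0$. All terms containing $\alpha$ now cancel, leaving
\begin{align}
T_c&=4\|\beta\|^2-\tfrac12|\mu|^2+\tfrac32|\mu+2\beta_0|^2\notag\\
&=4\|\beta-\beta_0\|^2+|\beta_0|^2+|\mu+3\beta_0|^2.\label{squares}
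\end{align}
The real part of $\nu\in\mathcal A$ is $-2\beta-W_0$. Therefore
$$\|\nu\|^2=8\|\beta-\beta_0\|^2+|\mu+4\beta_0|^2\le2T_c,$$
which proves the inequality.

Finally, $\xi''(e^{it})=-\frac14\sin t\;L_X(\cos t)$, so $\beta\equiv0$ iff $[L_X,L_Y]\equiv0$. If this holds, then $\mu=0$, because $\lambda L_X(\lambda)\to2\xi_0$ as $\lambda\to\infty$. So $T_c=0$ by \eqref{squares}. The coefficient of $(\lambda-z_j)^{-2}$ in $[L_X,L_Y]$ is $[X_j,Y_j]$, so $[X,Y]=0$ as well.
\end{proof}

\section{Construction of the Metrics}\label{metric}

\begin{proof}[Proof of Theorem \ref{main4}]
Write $h=\langle\Psi^{-1}\cdot,\cdot\rangle$, $x=\Psi X$, $y=\Psi Y$ and $\kappa=h(R(x,y)y,x)$. The Koszul formula gives $2\nabla_xy=[x,y]+\Psi B$, where $B=[x,Y]-[X,y]$. This yields P\"uttmann's formula \cite{Pu}
$$\kappa=\tfrac12\langle[x,Y]+[X,y],[x,y]\rangle-\tfrac34h([x,y],[x,y])+\tfrac14\langle\Psi B,B\rangle-\langle\Psi[x,X],[y,Y]\rangle .$$
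Substituting $[x,y]=N_\Psi+\Psi([x,Y]+[X,y])$ turns it into
$$\kappa=T_\Psi-\tfrac34h(N_\Psi,N_\Psi).$$
Put $b=sc$ and $Z=[X,Y]$. By \eqref{jacobi},
$$\langle[bX,Y],[X,bY]\rangle+\langle[bX,X],[bY,Y]\rangle=\langle Z,[bX,bY]\rangle.$$
Expanding $\Psi=1+b$ with the help of this identity, we find
$$N_\Psi=N_b-Z-2bZ,\qquad T_\Psi=|Z|^2+3\langle bZ,Z\rangle-3\langle Z,N_b\rangle+T_b.$$
Since $N_\Psi=(N_b-bZ)-\Psi Z$, it follows that
\begin{equation}\label{curv}
\kappa=\tfrac14|Z|^2+\tfrac34\langle bZ,Z\rangle-\tfrac32\langle Z,N_b\rangle+T_b-\tfrac34h(N_b-bZ,N_b-bZ).
\end{equation}

Let $\varepsilon=\|b\|<1/12$. As $b\geq 0$, we have
\begin{align*}
\tfrac34h(N_b-bZ,N_b-bZ)&\le\tfrac32|N_b|^2+\tfrac32\varepsilon\langle bZ,Z\rangle,\\
\tfrac32\langle Z,N_b\rangle&\le\tfrac18|Z|^2+\tfrac92|N_b|^2.
\end{align*}
Also $N_b=s^2N_c$ and $T_b=s^3T_c$, so $|N_b|^2\le2\varepsilon T_b$ by Proposition \ref{key}. Hence
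$$\kappa\ge\tfrac18|Z|^2+(1-12\varepsilon)T_b\ge0.$$
If $\kappa=0$, then $T_c=0$, so $[L_X,L_Y]\equiv0$. Conversely, if $[L_X,L_Y]\equiv0$, then $T_b$, $N_b$ and $Z$ vanish, and hence so do $N_\Psi$ and $\kappa$.
\end{proof}

\begin{corollary}\label{quotient}
For a closed subgroup $H\subseteq G^\ell$, the submersion metric on $H\backslash G^\ell$ is non-negatively curved. A plane has zero curvature iff its horizontal lift does.
\end{corollary}

\begin{proof}
By O'Neill's formula \cite{ON}, we need only show that the $A$-tensor vanishes on a horizontal zero-curvature plane $\operatorname{span}\{x,y\}$. The vertical space is spanned by right invariant Killing fields $K$, so it suffices to show $dK^\flat(x,y)=0$. In the left trivialization,
$$dK^\flat(x,y)=-\langle[x,K],Y\rangle+\langle[y,K],X\rangle-h(K,[x,y])=-h(K,N_\Psi),$$
and we have just seen that $N_\Psi=0$.
\end{proof}

We next compare these metrics with the classical ones. Say that a left invariant metric $\langle\Psi^{-1}\cdot,\cdot\rangle$ is \emph{supported on} a subalgebra $\mathfrak l$ if $\Psi-\Psi_1$ has image in $\mathfrak l$ for some bi-invariant metric $\langle\Psi_1^{-1}\cdot,\cdot\rangle$. A bi-invariant metric which is Cheeger deformed along a chain of subgroups is supported on the Lie algebra of the largest one.

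\begin{proposition}\label{new}
If $\g$ is simple, $\theta\neq1$ and $\ell=2$, the metrics of Theorem \ref{main4} are not supported on any proper subalgebra.
\end{proposition}

\begin{proof}
Write $c_{ij}$ for the blocks of $c$. Since $c_{12}$ is invertible, such a subalgebra projects onto both factors, so it is the graph of an automorphism $\phi$. Then $\phi^{-1}=(c_{11}-d)c_{12}^{-1}$ for some $d\in\R$. Thus $\phi$ is scalar on $\kk$ and on $\p$, which forces $\phi=1$ or $\phi=\theta$. Eliminating $d$ gives $1/(1+r_1^2)=1/(1\pm r_1r_2)$, contrary to $|r_1|\ne|r_2|$.
\end{proof}

From now on, $G=SU(3)$ and $\theta$ is complex conjugation, so $\kk=\mathfrak{so}(3)$. We identify $\Delta G\backslash(G\times G)$ with $G$ by $(g_1,g_2)\mapsto g_1^{-1}g_2$. After left translation, the horizontal vectors at $(e,g)$ are
\begin{equation}\label{horiz}
\Psi(X,-g^{-1}Xg),\qquad X\in\g.
\end{equation}

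\begin{proposition}\label{nocheeger}
Suppose a left invariant metric on $G\times G$ is supported on $\mathfrak l$, where $\mathfrak l$ is the diagonal or a product of two proper subalgebras. Then the induced metric on $G$ has a zero-curvature plane at every point.
\end{proposition}

\begin{proof}
Every $g$ commutes with a non-zero element of $\g$, and two proper subalgebras never span $\mathfrak{su}(3)$. So there is a horizontal vector $\Psi X\ne0$ with $X\perp\mathfrak l$. As $G$ has rank $2$, there is an independent horizontal vector $\Psi Y$ with $[X,Y]=0$. Rescale the two factors so that $\Psi_1=1$, and put $b=\Psi-1$. Then $bX=0$ and $[X,bY]\perp\mathfrak l$, so $N_b=0$, $T_b=0$ and $N_\Psi=0$. Formula \eqref{curv} and the formula for $dK^\flat$ hold for every left invariant metric, and they give the claim.
\end{proof}

\section{Almost Positive Curvature}\label{apc}

Take $\ell=2$ and $r_1>0>r_2$, so that $z_1>0>z_2$ and $z_1+z_2\ne0$. The opposite signs are essential to the argument. Put $\tau=z_2/z_1$, $w=\lambda^2$ and $w_j=z_j^2$.

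Dividing by $i$, we identify $\g$ with the traceless Hermitian matrices. Then $\theta X=-\overline X$. For $X\in\g$ and a unit vector $u\in\C^3$, set
$$X^\sharp=X^2-\tfrac13\tr(X^2)I,\qquad P_u=uu^*-\tfrac13I.$$
A \emph{Cartan plane} is a $2$-dimensional commutative subspace of $\g$. It consists of the elements which are diagonal in some unitary basis. We may identify it with $\C$ by letting $u\in\C$ have eigenvalues $2\re(ue^{2\pi ik/3})$. Then $u^\sharp=\overline u^2$ and $\det u=2\re u^3$. In particular, $X^\sharp=0$ only if $X=0$. We call $X$ \emph{regular} if its eigenvalues are distinct, or equivalently if $X$ and $X^\sharp$ are independent. Otherwise $X$ is a multiple of some $P_u$.

Let $\PP$ be the $\R[w]$-module of polynomials in $\lambda$ with coefficients in $\g$, whose even coefficients are real and whose odd coefficients are purely imaginary. Let $\PP_d$ consist of those of degree at most $d$ in $\lambda$. The module $\PP$ is closed under $\sharp$. If $F\in\PP$ vanishes at a real number $z\ne0$, then $F/(w-z^2)\in\PP$.

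For $X=(X_1,X_2)$, the polynomial $(w-w_1)(w-w_2)L_X/(2w_1-2w_2)$ is the unique element of $\PP_3$ with values $z_1X_1$ at $z_1$ and $-z_2X_2$ at $z_2$. Thus the horizontal vector \eqref{horiz} corresponds to the polynomial $F_X\in\PP_3$ determined by
\begin{equation}\label{glue}
F_X(z_1)=z_1X,\qquad gF_X(z_2)g^{-1}=z_2X.
\end{equation}
By Theorem \ref{main4} and Corollary \ref{quotient}, there is a zero-curvature plane at $g$ iff $F_X$ and $F_Y$ commute for some independent $X,Y\in\g$.

\begin{lemma}\label{module}
Suppose $F,F'\in\PP$ commute and are independent over $\R(w)$. Let $\Lambda$ be the set of elements of $\PP$ commuting with both. Then $\Lambda$ is commutative and closed under $\sharp$. It has an $\R[w]$-basis $E_1,E_2$, of degrees $d_1\le d_2$, with the following properties.

(a) $\deg(pE_1+qE_2)=\max\{\deg pE_1,\deg qE_2\}$ for $p,q\in\R[w]$.

(b) The degrees $d_1,d_2$ are not both odd. If $d_1=1$, one may take $E_2=E_1^\sharp$.

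(c) For real $z\neq0$, the values $E_1(z),E_2(z)$ span a Cartan plane $\Lambda(z)$.

(d) If $d_1=0$, all values of elements of $\Lambda$ have a common real eigenvector.
\end{lemma}

\begin{proof}
The symmetry $\lambda\mapsto-\lambda$ shows that elements of $\PP$ which are dependent over $\R(\lambda)$ are dependent over $\R(w)$. So $F(\lambda),F'(\lambda)$ span a Cartan plane for generic real $\lambda$, and $\Lambda$ is the intersection of $\PP$ with their $\R(w)$-span. Hence $\Lambda$ is commutative and closed under $\sharp$.

Choose $E_1\in\Lambda\setminus\{0\}$ of least degree, and $E_2\in\Lambda\setminus\R(w)E_1$ of least degree. Their leading coefficients are independent, since otherwise $d_2-d_1$ is even and we could lower the degree of $E_2$. This gives (a), even for $p,q\in\R(w)$. If $pE_1+qE_2\in\Lambda$ with $p,q\in\R(w)$, subtract the polynomial parts of $p$ and $q$. By minimality, the remainder is zero. So $E_1,E_2$ is a basis.

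The leading coefficients commute, and commuting elements of $\mathfrak{so}(3)$ are dependent. So $d_1,d_2$ are not both odd. If $d_1=1$, then $E_1^\sharp$ has degree exactly $2$, so it is a valid choice of $E_2$. If a real combination of $E_1,E_2$ vanished at $z$, we could divide it by $w-z^2$ within $\Lambda$, which proves (c). For (d), take a real eigenvector belonging to a simple eigenvalue of the real matrix $E_1$.
\end{proof}

Suppose a real unit vector $v$ is an eigenvector of every value of $F\in\PP$. Then $F=p(w)P_v+\pi(F)$, where $\pi(F)\in\PP$ annihilates $v$. Commuting traceless Hermitian $2\times2$ matrices are proportional. It follows that two commuting elements of $\PP_1$ which annihilate $v$ are dependent over $\R$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Suppose $X,Y$ are independent and $F_X,F_Y$ commute. Then $\ft=\operatorname{span}\{X,Y\}$ is a Cartan plane. Apply Lemma \ref{module} to $F_X,F_Y$. We have $d_2\le3$, so $d_1\le2$ by (b).

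Suppose $d_1=2$. By (a), $\Lambda\cap\PP_3$ is $2$-dimensional, so we may assume $E_1=F_X$ and $E_2=F_Y$. Write $E_1^\sharp=pE_1+qE_2$, where $p,q$ have degree at most one in $w$. Write $X^\sharp=aX+bY$. By \eqref{glue}, $p(w_j)=az_j$ and $q(w_j)=bz_j$ for $j=1,2$. Thus $p$ and $q$ are multiples of
$$\varphi(w)=\frac{w+z_1z_2}{z_1+z_2}.$$
The number $z=\sqrt{-z_1z_2}$ is real, and $E_1(z)^\sharp=0$. So $E_1(z)=0$, and $E_1/\varphi$ is a constant element of $\Lambda$. This is a contradiction.

Suppose $d_1=1$. Every element of $\Lambda\cap\PP_3$ has the form $p(w)E_1+qE_1^\sharp$ with $q\in\R$. We may choose $X$ so that $q=0$ for $F_X$. Then $E_1(z_1)=t_1X$ and $gE_1(z_2)g^{-1}=t_2X$ with $t_1,t_2\in\R$. If $q$ is the coefficient for $F_Y$, then \eqref{glue} gives
$$z_jY\equiv qt_j^2X^\sharp\pmod{\R X},\qquad j=1,2.$$
This is impossible, because $z_1$ and $z_2$ have opposite signs.

So $d_1=0$. Let $v$ be a real unit eigenvector as in (d). By \eqref{glue}, both $v$ and $gv$ are common eigenvectors of $\ft$. Hence either $gv\in\C v$, or else $gv\perp v$ and $\ft=\operatorname{span}\{P_v,P_{gv}\}$.

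If $gv\in\C v$, there is always a zero-curvature plane: take $X=P_v$ and any $Y\ne0$ which annihilates $v$. If $gv\perp v$, take $X=P_v$ and $Y=P_{gv}$. Then $F_X$ and $F_Y$ preserve $\C v$. Up to non-zero constants,
\begin{align*}
\pi(F_X)&=(w-w_1)\left(\re Q_-+i\lambda z_2^{-1}\im Q_-\right),\\
\pi(F_Y)&=(w-w_2)\left(\re Q_++i\lambda z_1^{-1}\im Q_+\right).
\end{align*}
These commute iff the two factors in $\PP_1$ are proportional, which is condition 2.

Both conditions define compact semi-algebraic sets. The first is a union of conjugates of $U(2)$ indexed by $\R P^2$, and has dimension $6$. In the second, $v$ and the line $\C gv\subseteq v^\perp$ each depend on two parameters. They determine the line $\C g^{-1}v$ up to two choices, and the three lines determine $g$ up to a $2$-torus. So this set has dimension at most $6$. This proves Theorem \ref{main2}, and shows that the metric is almost positively curved.

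Right translations by $\Delta SO(3)$ and by the center of $G\times G$ are isometries. On $G$, they induce conjugation by $SO(3)$ and translation by the center. Finally, the metric converges smoothly to a bi-invariant one as $s\to0$.
\end{proof}

For $[x]\in\C P^2=U(2)\backslash G$, the orthogonal complement of the isotropy algebra is $\mathfrak m_x=\{xu^*+ux^*:u\perp x\}$. Two elements of $\mathfrak m_x$ commute only if they are dependent. A non-zero element of $\mathfrak m_x$ has eigenvalues $t,0,-t$, so it is regular, and it confines $[x]$ to a circle. A Cartan plane contains exactly three lines of such elements.

All sets in the following counts are semi-algebraic. When we say that an object depends on $d$ parameters, we mean that it lies in such a set of dimension at most $d$.

\begin{proposition}\label{cp2}
The metric induced on $\C P^2\times\C P^2=(U(2)\times U(2))\backslash G^2$ is almost positively curved.
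\end{proposition}

\begin{proof}
By Proposition \ref{key}, a zero-curvature plane at $([x],[x'])$ comes from a commuting pair. So it is spanned by $\Psi(X,0)$ and $\Psi(0,X')$, with $X\in\mathfrak m_x$ and $X'\in\mathfrak m_{x'}$. The corresponding polynomials are $(w-w_2)E$ and $(w-w_1)E'$, where $E,E'\in\PP_1$ commute and $\det E(z_1)=\det E'(z_2)=0$. The lines $\R E$ and $\R E'$ confine $([x],[x'])$ to a $2$-torus. It therefore suffices to show that this pair of lines depends on $5$ parameters.

For $a\in\R^3$, let $A_a$ be the matrix of $y\mapsto a\times y$. For real symmetric $S$,
\begin{equation}\label{det}
\det(S+i\lambda A_a)=\det S-w\,a^TSa .
\end{equation}
If the lines coincide and $E=S+i\lambda A_a$, then $\det S=a^TSa=0$. This has codimension two in the projective space of $\PP_1\cong\R^8$, so it leaves $5$ parameters.

Suppose the lines differ. The coefficients of $\lambda$ commute, so they are dependent. Hence some non-zero real combination of $E,E'$ is constant, and $E,E'$ have a common real eigenvector $v$. Then $\pi(E)$ and $\pi(E')$ are multiples of one $n\in\PP_1$, so $E,E'\in\R P_v+\R n$. The pair $(\R v,\R n)$ depends on $4$ parameters, and it determines $\R E,\R E'$ up to finitely many choices.
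\end{proof}

\section{Quasi-Positive Curvature in Rank $3$}\label{rank3}

Keep $z_1,z_2$ as above, take $\ell=3$, and choose $r_3$ so that $z_3=\sqrt{-z_1z_2}$. This is possible because $z_3$ lies strictly between $|z_1|$ and $|z_2|$. Note that $\varphi(w_3)=0$. We give
$$SU(3)\times\C P^2=(\Delta G\times U(2))\backslash G^3$$
the metric of Corollary \ref{quotient}.

The horizontal vectors over $(g,[x])$ are $\Psi(Y,-g^{-1}Yg,Y_3)$ with $Y_3\in\mathfrak m_x$. Clearing denominators in \eqref{cdef} and rescaling, such a vector corresponds to $\Phi\in\PP_5$ with
\begin{equation}\label{glue3}
\Phi(z_1)=w_1Y,\qquad g\Phi(z_2)g^{-1}=w_2Y,\qquad\Phi(z_3)\in\mathfrak m_x .
\end{equation}
Here $\Phi(z_3)$ is a fixed non-zero multiple of $Y_3$. If $Y_3=0$, then $\Phi=\varphi F_Y$.

One family of zero-curvature planes is too large to be excluded by counting parameters. The next lemma provides an open set which it misses.

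\begin{lemma}\label{open}
There is a neighborhood $\mathcal U$ of $[e_3]\in\C P^2$ with the following property. Suppose that $[x]$ and an eigenline of $g$ lie in $\mathcal U$. If $\deg F_X\le2$ and $F_X(z_3)^\sharp\in\mathfrak m_x$, then $F_X(z_3)=0$.
\end{lemma}

\begin{proof}
Let $M=F_X(z_3)$. Since $\deg F_X\le2$, \eqref{glue} shows that $X-g^{-1}Xg$ is real. Linear interpolation in $w$ gives
$$\re M=\frac{-z_1z_2}{z_1-z_2}\,(X-g^{-1}Xg).$$
So $e^*(\re M)e=0$ for every eigenvector $e$ of $g$. If the lemma failed for every $\mathcal U$, then normalizing and passing to a limit would give $M\ne0$ with $M_{33}=0$ and $M^\sharp\in\mathfrak m_{e_3}$. Write
$$M=\begin{bmatrix}B&u\\u^*&0\end{bmatrix}.$$
The condition $M^\sharp\in\mathfrak m_{e_3}$ says that $B^2+uu^*=|u|^2I$. As $B$ is traceless, $B^2$ is scalar. Hence $u=0$ and then $B=0$, a contradiction.
\end{proof}

Let $\mathcal O$ be the set of $(g,[x])$ such that:
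\begin{itemize}
\item $g$ has distinct eigenvalues and satisfies neither condition of Theorem \ref{main2};
\item $gv\not\perp v$ for all $v\neq0$;
\item $[x]$ and an eigenline of $g$ lie in $\mathcal U$.
\end{itemize}
This set is open. It is non-empty, as one sees by taking $g$ near the identity. Since $\dim\mathcal O=12$, the next proposition, together with Proposition \ref{cp2}, proves Theorem \ref{main3}.

\begin{proposition}
The points of $\mathcal O$ with a zero-curvature plane depend on $11$ parameters.
\end{proposition}

\begin{proof}
Commuting elements of $\mathfrak m_x$ are dependent. So a zero-curvature plane has a basis whose polynomials are $\varphi F$ and $\Phi$, where $F=F_X\neq0$ and $\Phi$ is as in \eqref{glue3}. By Theorem \ref{main2} and the choice of $g$, we have $\Phi(z_3)\ne0$. Thus $\Phi(z_3)$ is regular, and Lemma \ref{module} applies to $\Phi,\Phi^\sharp$. The resulting module $\Lambda$ contains $F$.

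The Cartan plane $\Lambda(z_3)$ confines $[x]$ to finitely many circles. In addition, one of the following holds.

(i) $Y\in\R X$. Then we may assume $Y=0$, so $\Phi=(w-w_1)(w-w_2)E$ with $E\in\Lambda\cap\PP_1$ and $\det E(z_3)=0$.

(ii) $Y\notin\R X$. Then $g\Lambda(z_2)g^{-1}=\Lambda(z_1)=\operatorname{span}\{X,Y\}$, so $\Lambda$ determines $g$ up to $2$ parameters.

\medskip\noindent\emph{Case 1: $d_1=0$.}
Let $v$ be as in Lemma \ref{module}(d). The vectors $v$ and $gv$ are eigenvectors of $X$ and $Y$, and they are neither parallel nor orthogonal. So $X$ and $Y$ are multiples of $P_e$, where $e\perp v,gv$, and (i) holds. Put $n=\pi(E)$, which is non-zero because $E(z_3)$ is regular. Then $e$ and $g^{-1}e$ are eigenvectors in $v^\perp$ of $n(z_1)$ and $n(z_2)$, respectively. We have $4$ parameters for $(\R v,\R n)$, then $4$ for $g$ and $1$ for $[x]$. The total is $9$.

\medskip\noindent\emph{Case 2: $d_1=1$.}
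Here $\Lambda$ has a basis $E,E^\sharp$, and $\R E$ depends on $7$ parameters. Each $E(z_j)$ is regular. Since $F=p(w)E+qE^\sharp$, with $p$ linear and $q$ constant, $\R F$ adds $2$ parameters.

Suppose $X$ is regular. The non-trivial equation $w_2\tr F(z_1)^2=w_1\tr F(z_2)^2$ reduces these $9$ parameters to $8$. By \eqref{glue}, $F$ determines $g$ up to $2$ parameters. With $[x]$, the total is $11$.

Suppose $X$ is not regular. Then $q\neq0$, and there are only three possibilities for each $p(w_j)/q$, so $\R F$ adds no parameters. In situation (ii), the total is $7+2+1$. In situation (i), we have $\det E(z_3)=0$, and the total is $6+4+1$.

\medskip
In the remaining cases $d_1\ge2$, so (ii) holds. It is then enough to show that $\Lambda$ depends on $8$ parameters.

\medskip\noindent\emph{Case 3: $d_1=2$ and $\deg F=2$.}
Write $X^\sharp=aX+bY$. The element $F^\sharp-a\varphi F-b\Phi$ of $\Lambda\cap\PP_5$ vanishes at $z_1$ and $z_2$. So it is $(w-w_1)(w-w_2)$ times an element of $\Lambda\cap\PP_1=0$. Hence $F(z_3)^\sharp=b\Phi(z_3)\in\mathfrak m_x$. By Lemma \ref{open}, $F(z_3)=0$. Then $F/\varphi\in\Lambda$ is constant, so this case does not occur.

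\medskip\noindent\emph{Case 4: $d_1=3$.}
We may take $E_1=F$, and $d_2=4$ by Lemma \ref{module}(b). Modulo $\R[w]F$, we have $\Phi\equiv bE_2$ and $F^\sharp\equiv q(w)E_2$. Here $b$ is a non-zero constant, and $q$ has degree exactly one because $\deg F^\sharp=6$. Evaluating at $z_1$ and $z_2$ gives $bX^\sharp\equiv q(w_j)Y\pmod{\R X}$ for $j=1,2$. So $q(w_1)=q(w_2)$, and this case does not occur either.

\medskip\noindent\emph{Case 5: $d_1=2$ and $\deg F=3$.}
Now $E=E_1$ and $F$ form a basis of $\Lambda$, and $E^\sharp=p(w)E+qF$ with $p$ linear and $q$ constant. The terms of degree $4$ show that the leading coefficient of $E$ is not regular. After scaling,
$$E=wP_v+i\lambda A_a+S,\qquad p=\tfrac13w+p_0,$$
with $v,a,S$ real.

\emph{Suppose $q\ne0$}, and scale $F$ so that $q=1$. Then $E$ determines $\Lambda$. Let $u_1,u_2\in\Lambda(z_1)\cong\C$ represent $E(z_1)$ and $gE(z_2)g^{-1}$. By \eqref{glue},
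$$z_jX=\overline u_j^2-p(w_j)u_j,\qquad j=1,2.$$
For real $t$, the map $u\mapsto\overline u^2-tu$ has finite fibers, as one sees by eliminating $\overline u$. So the three real parameters $(p_0,u_2)$ determine $u_1$ up to finitely many choices.

We may take $Y=E(z_1)$. The coefficients of $\Phi$ in the basis $E,F$ are linear in $w$, so \eqref{glue3} determines them from $(p_0,u_1,u_2)$. If $u_3\in\Lambda(z_3)\cong\C$ represents $E(z_3)$, then $\Phi(z_3)=\alpha u_3+\beta\overline u_3^2$ with $(\alpha,\beta)\neq(0,0)$ known. The modulus $|u_3|\ne0$ is also known, since $\tr E^2$ is quadratic in $w$ with leading coefficient $2/3$. The equation $\det\Phi(z_3)=0$ is a non-trivial trigonometric equation for $\arg u_3$, so it has finitely many solutions. As $\det E$ is cubic in $w$ with fixed leading coefficient, the characteristic polynomial of $E$ depends on $3$ parameters.

We claim that the $E$ with a given characteristic polynomial depend on $5$ parameters. The spectrum of $S=E(0)$ is fixed, so $(v,S)$ depends on $5$ parameters. By \eqref{det},
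\begin{align*}
\tr E^2&=\tfrac23w^2+2w(v^TSv+|a|^2)+\tr S^2,\\
\det E&=\det(wP_v+S)-w\,a^T(wP_v+S)a.
\end{align*}
So $(v,S)$ determines $|a|^2$, $a^TP_va$ and $a^TSa$. The first two confine $a$ to at most two circles with axis $v$. The third leaves finitely many points, unless the quadratic form $S$ is scalar on $v^\perp$. The exceptional pairs $(v,S)$ depend on $3$ parameters, because a non-zero traceless $S$ is scalar on at most two planes. This proves the claim, so $\Lambda$ depends on $8$ parameters.

\emph{Suppose $q=0$.} Then $E+pI=w\,vv^*+i\lambda A_a+S+p_0I$ has rank at most one, and it is positive semi-definite for large real $|\lambda|$. Its compression to $v^\perp$ is affine in $\lambda$, hence constant and real. Let $e\in v^\perp$ be a real unit vector in the kernel of this compression. Then $(E+pI)e=0$. In a real orthonormal basis $v,v'$ of $e^\perp$,
$$E+pI=\begin{bmatrix}w+\sigma^2/\rho^2&\sigma+i\lambda\rho\\ \sigma-i\lambda\rho&\rho^2\end{bmatrix}$$
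with $\sigma,\rho\in\R$. Here $\rho\ne0$, since otherwise $E\in\R[w]P_v$ and $d_1=0$. So $E$ depends on $5$ parameters.

Put $n=\rho^2v-(\sigma-i\lambda\rho)v'$. The elements of $\PP_3$ commuting with $E$ are spanned by $P_e$, $wP_e$, $E$, and the polynomials
$$E_f=f\,ne^*+\overline f\,en^*.$$
Here $f$ is a scalar polynomial of degree at most $2$, with real even coefficients and imaginary odd coefficient. This space has dimension $6$.

Adding $(w-w_2)(t_1P_e+t_2(ne^*+en^*))$ to $F$ does not change $F(z_2)$. The eigenvalue of $F(z_1)$ on the image of $(E+pI)(z_1)$ is a non-constant affine function of $t_1$ alone. Also, $\tr F(z_1)^2$ is a non-constant quadratic function of $t_2$. Thus $F(z_1)/z_1$ is conjugate to $F(z_2)/z_2$ for only finitely many $(t_1,t_2)$. It follows that $F$ depends on $4$ parameters and $\R F$ on $3$. So $\Lambda$ again depends on $8$ parameters.
\end{proof}

\begin{thebibliography}{GFL2}

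\bibitem[BH]{BH} S. Brendle and P.-K. Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

\bibitem[Ch]{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973), 623--628.

\bibitem[DN]{DN} J. DeVito and E. Nance, \emph{Almost positive curvature on an irreducible compact rank $2$ symmetric space}, Int. Math. Res. Not. (2020), no. 5, 1346--1365.

\bibitem[DW]{DW} J. DeVito and J. West, \emph{Almost positively curved generalized Eschenburg spaces}, arXiv:2511.17751.

\bibitem[Ga]{Ga} M. Gaudin, \emph{Diagonalisation d'une classe d'hamiltoniens de spin}, J. Physique 37 (1976), 1087--1098.

\bibitem[GFL1]{GFL1} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.

\bibitem[GFL2]{GFL2} S. Guo, E. X. Fang and J. Lu, \emph{A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

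\bibitem[GL]{GL} M. Gao and Y. Liu, \emph{Quasipositive and almost positive sectional curvature on finite quotients of Wallach spaces}, arXiv:2611.12029.

\bibitem[HT]{HT} J. Huizenga and K. Tapp, \emph{Invariant metrics with nonnegative curvature on $SO(4)$ and other Lie groups}, Michigan Math. J. 55 (2007), 609--630.

\bibitem[Ke]{Ke} M. Kerin, \emph{Some new examples with almost positive curvature}, Geom. Topol. 15 (2011), 217--260.

\bibitem[KT]{KT} M. Kerr and K. Tapp, \emph{A note on quasi-positive curvature conditions}, Differential Geom. Appl. 34 (2014), 63--79.

\bibitem[ON]{ON} B. O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. 13 (1966), 459--469.

\bibitem[P\"u]{Pu} T. P\"uttmann, \emph{Optimal pinching constants of odd dimensional homogeneous spaces}, Invent. Math. 138 (1999), 631--684.

\bibitem[STS]{STS} M. A. Semenov-Tian-Shansky, \emph{What is a classical $r$-matrix?}, Funct. Anal. Appl. 17 (1983), 259--272.

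\bibitem[Wi]{Wi} B. Wilking, \emph{Manifolds with positive sectional curvature almost everywhere}, Invent. Math. 148 (2002), 117--141.

\bibitem[Zi]{Zi} W. Ziller, \emph{Examples of Riemannian manifolds with non-negative sectional curvature}, Surv. Differ. Geom. 11 (2007), 63--102.

\end{thebibliography}

\end{document}
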